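\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{thm}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ss}{\mathbf{S}}

\begin{document}
\title{Minimal dilatations of fibred knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that among hyperbolic fibred knots of genus~$g$ in the three-sphere,
the $g$th power of the minimal dilatation has lower limit equal to the square
of the golden ratio, and that it does not converge. For every large genus
congruent to two modulo three, we find the minimal dilatation and show that a
single knot attains it, up to mirror image. We also show that the three-sphere
and the lens spaces are the only closed orientable three-manifolds in which
the lower limit is finite. The main step is to show that every sequence of
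fibred knots of small dilatation accumulates at a braid in a disc or in an
annulus.
\end{abstract}
\maketitle

\section{Introduction}
A nontrivial fibred knot is hyperbolic exactly when its monodromy is
pseudo-Anosov~\cite{Th3}. A hyperbolic fibred knot~$K$ therefore has a
\emph{dilatation}~$\lambda(K)>1$. This article is concerned with how small the
dilatation can be in terms of the genus. For a closed orientable
three-manifold~$M$, let~$\delta_g(M)$ be the minimal dilatation of a
hyperbolic fibred knot in~$M$ whose fibre has genus~$g$, or~$\infty$ if there
is no such knot. Let~$\varphi=\frac{1+\sqrt5}{2}$, and let~$\nu\approx1.7221$
be the largest real root of~$x^4-x^3-x^2-x+1$.

\begin{thm}
\label{limits}
The sequence~$\delta_g(\Ss^3)^g$ does not converge. More precisely,
\begin{enumerate}
\item[(a)] along~$g\equiv2\pmod 3$, it converges to~$\varphi^2\approx2.618$,
\item[(b)] along each of the other two residue classes modulo~$3$, its lower
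limit is~$\nu^2\approx2.966$ and its upper limit is at
most~$\frac{5+\sqrt{21}}{2}\approx4.791$.
\end{enumerate}
\end{thm}

In case~(a), we identify the minimisers. For~$m\ge1$, let~$K_m$ be the closure
of the three-strand braid~$\sigma_1\sigma_2^{-1}(\sigma_1\sigma_2)^{3m}$.

\begin{thm}
\label{exact}
For all sufficiently large~$g=3m-1$, the number~$\delta_g(\Ss^3)$ is the
largest real root of
$$x^{2g+2}-x^{g+2}-x^{g+1}-x^{g}+1.$$
The only hyperbolic fibred knots of genus~$g$ in~$\Ss^3$ with this dilatation
are~$K_m$ and its mirror image.
\end{thm}

In most three-manifolds, the dilatations are much larger. In the next
statement, we do not count~$\Ss^1\times\Ss^2$ as a lens space.

\begin{thm}
\label{lens}
A closed orientable three-manifold~$M$
satisfies $\liminf_{g\to\infty}\delta_g(M)^g<\infty$ if and only if it
is~$\Ss^3$ or a lens space.
\end{thm}

The golden ratio bound also holds for links with any number of components. We
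write~$\chi(L)$ for the Euler characteristic of the fibre of a fibred
link~$L$.

\begin{thm}
\label{links}
Let~$M$ be a closed orientable three-manifold which does not fibre over the
circle. If~$L_i\subset M$ are hyperbolic fibred links
with~$|\chi(L_i)|\to\infty$, then
$$\liminf_{i\to\infty}\lambda(L_i)^{|\chi(L_i)|}\ge\varphi^4.$$
\end{thm}

Our proofs use compactness, so they give no explicit threshold in
Theorem~\ref{exact}. We do not determine the upper limits in
Theorem~\ref{limits}(b).

\subsection*{Motivation}
Let~$\delta_g$ be the minimal dilatation among all pseudo-Anosov maps of the
closed orientable surface of genus~$g$. Penner proved that~$g\log\delta_g$
stays between two positive constants~\cite{Pe2}. McMullen asked whether it
converges~\cite{Mc}. The golden ratio conjecture, which goes back to
Hironaka~\cite{Hi}, predicts that~$\delta_g^g\to\varphi^2$. Both problems are
open, and we do not solve them for closed surfaces.

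The same problems arise for every natural family of mapping classes,
see~\cite{Hi2}. The order of magnitude is known for several families, for
instance for the fibred double branched covers of certain three-manifolds, by
work of Hirose and Kin~\cite{HK}. Sharp constants are rare. Hironaka and Tsang
proved the bound~$\lambda^{|\chi|}\ge\varphi^4$ for maps which have at least
two orbits of punctures and no singularities away from the
punctures~\cite{HT}. Tsang and Zeng found the minimal dilatation of braids on
many strands~\cite{TZ}.

We treat the monodromies of fibred knots. For this family,
Theorem~\ref{limits} gives a negative answer to McMullen's question and shows
that the golden ratio is the sharp asymptotic lower bound. This does not
follow from~\cite{HT}. The monodromy of a knot can have about~$4g$ interior
singularities, and puncturing them can triple the Euler characteristic. Our
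results make no assumption on the singularities.

\subsection*{The minimising examples}
The knot~$K_m$ is obtained from the closure of~$\sigma_1\sigma_2^{-1}$ by
inserting~$m$ full twists. For example,~$K_2$ is the~$(-2,3,7)$-pretzel knot,
whose dilatation is Lehmer's number. The examples themselves are not new.
Their monodromies belong to the family that Hironaka obtained from the fibred
face of the braid~$\sigma_1\sigma_2^{-1}$ in~\cite{Hi}, using a computation of
McMullen~\cite{Mc}. Our contribution is the lower bound and the uniqueness.

\subsection*{From knots to braids}
By a theorem of Farb, Leininger and Margalit~\cite{FLM}, maps of small
dilatation arise by Dehn filling from the fibrations of finitely many
three-manifolds. Along a subsequence, the fibrations converge projectively to
a class inside a fibred cone. We observe that this class vanishes on the
meridian of the knot. In the limit, the knot is therefore transverse to the
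fibres, rather than their boundary. Since infinitely many fillings give the
same manifold~$M$, these fibres must be discs or annuli. This turns a problem
in large genus into a problem in genus zero, where the theorem of Tsang and
Zeng applies. Braid axes have also been recognised from the asymptotics of
twist families of knots by Baker and Motegi~\cite{BM}, who use genera instead
of dilatations.
\medskip

\noindent
\textbf{Organisation.}
Section~\ref{cones_section} contains the background on fibred cones and a
result on manifolds with many equal Dehn fillings.
Section~\ref{braid_section} deals with braids and with the knots obtained from
them by twisting. In Section~\ref{limit_section}, we describe the limits of
fibred links of small dilatation and prove Theorems~\ref{lens}
and~\ref{links}. Theorems~\ref{limits} and~\ref{exact} are proved in
Section~\ref{sphere_section}.

\section{Fibred cones and Dehn fillings}
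\label{cones_section}
All three-manifolds are compact, connected and orientable, and their boundary
is a possibly empty union of tori. A three-manifold is \emph{hyperbolic} if
its interior has a complete hyperbolic metric of finite volume, and a link is
hyperbolic if its exterior is. When speaking of pseudo-Anosov maps, we regard
boundary components as punctures. A \emph{fibred link} in a closed manifold is
a nonempty link together with a fibration of its exterior over the circle,
whose cohomology class takes the value~$\pm1$ on every meridian.

A \emph{slope} on a torus~$T$ is a primitive element of~$H_1(T;\Z)$, up to
sign. We write~$\langle\cdot,\cdot\rangle$ for the intersection form
and~$|\cdot|$ for some fixed norm on~$H_1(T;\R)$.

\begin{thm}[Thurston~\cite{Th1}, Fried~\cite{Fr1,Fr2}]
\label{fried}
Let~$Y$ be a hyperbolic three-manifold. There are a norm~$\|\cdot\|$
on~$H^1(Y;\R)$ and finitely many disjoint open convex cones in~$H^1(Y;\R)$,
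the fibred cones, with the following properties.
\begin{enumerate}
\item An integral class~$\eta$ is induced by a fibration over the circle if
and only if it lies in a fibred cone. If it is also primitive, then the
fibre~$F$ is connected,~$\|\eta\|=|\chi(F)|$, and the monodromy is
pseudo-Anosov, with a dilatation that we denote by~$\lambda(\eta)$.
\item There is a continuous function~$E$ on the union of the fibred cones,
invariant under nonzero scalars, such that~$E(\eta)=\|\eta\|\log\lambda(\eta)$
for primitive integral~$\eta$. For every~$c$, the classes~$\omega$
with~$\|\omega\|=1$ and~$E(\omega)\le c$ form a compact set.
\item The suspension flow of the monodromy of one primitive class in a fibred
cone has the fibres of all the others as cross-sections. The first return
maps are their pseudo-Anosov monodromies.
\end{enumerate}
\end{thm}

\begin{thm}[Farb--Leininger--Margalit~\cite{FLM}]
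\label{flm}
Let~$c>0$. Consider all orientation-preserving pseudo-Anosov maps of connected
surfaces~$S$ of finite type whose dilatation
satisfies~$|\chi(S)|\log\lambda\le c$. After the surfaces are punctured at all
singularities, the mapping tori fall into finitely many homeomorphism types.
\end{thm}

We will use the following standard facts about filling. Let~$\eta$ be a
primitive integral class in a fibred cone of~$Y$, and let~$r$ be a slope on a
boundary torus~$T$ with~$\eta(r)=0$. The fibre meets~$T$ in some number~$k\ge1$
of parallel copies of~$r$. They are permuted cyclically by the monodromy, and
\begin{equation}
\label{boundary}
\eta(v)=\pm k\langle r,v\rangle\qquad\text{for all }v\in H_1(T;\R).
\end{equation}
The fibration extends over the Dehn filling along~$r$, and the core of the
filling meets each fibre transversely in~$k$ points. If the invariant
foliations have at least two prongs at these~$k$ punctures, then the extended
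monodromy is pseudo-Anosov with the same dilatation.

\subsection{Braided triples}
Let~$J$ be a possibly empty hyperbolic link in the interior of a
three-manifold~$X$, with exterior~$Y$. We identify~$H^1(X;\R)$ with the
subspace of~$H^1(Y;\R)$ of classes that vanish on the meridians of~$J$. We
call~$(X,J,\omega)$ a \emph{braided triple} if~$\omega\in H^1(X;\R)$ lies in a
fibred cone~$\mathcal C$ of~$Y$. The norm and the function~$E$ always refer
to~$Y$.

The cone~$\mathcal U=\mathcal C\cap H^1(X;\R)$ is an open neighbourhood
of~$\omega$ in~$H^1(X;\R)$. By the facts above, every primitive integral
class~$\eta\in\mathcal U$ is induced by a fibration of~$X$ which is transverse
to~$J$. In particular, every component of~$J$ has infinite order
in~$H_1(X;\Z)$.

\begin{prop}
\label{filling}
Let~$(X,J,\omega)$ be a braided triple with~$\partial X\ne\emptyset$. For each
boundary torus~$T$ of~$X$, let~$r_i(T)$ be a sequence of slopes such that
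$$|r_i(T)|\to\infty\qquad\text{and}\qquad
\frac{\omega(r_i(T))}{|r_i(T)|}\to0.$$
Let~$M_i$ be the closed manifold obtained by filling each~$T$ along~$r_i(T)$.
If all the~$M_i$ are homeomorphic, then~$X$ is a solid torus
or~$T^2\times[0,1]$.
\end{prop}

\begin{proof}
Let~$\Sigma$ be the fibre in~$X$ of a primitive integral class
in~$\mathcal U$. It is connected and has nonempty boundary.

\emph{Case 1:~$\chi(\Sigma)\ge0$.}
Then~$\Sigma$ is a disc or an annulus. Hence~$X$ is a solid torus,
$T^2\times[0,1]$, or the twisted interval bundle over the Klein bottle. We
have to exclude the last possibility. In that case,
$\pi_1(X)=\langle x,y\mid yxy^{-1}=x^{-1}\rangle$, and the boundary subgroup
is the subgroup~$\langle x,y^2\rangle\cong\Z^2$ of index two. The normal
closure of a slope~$x^py^{2q}$ is generated by~$x^py^{2q}$
and~$x^{-p}y^{2q}$. If~$pq\neq0$, the filled manifold therefore has a
fundamental group of order~$4|pq|$. So the groups~$\pi_1(M_i)$ are eventually
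finite, with orders tending to infinity. This is a contradiction.

\emph{Case 2:~$\chi(\Sigma)<0$.}
We show that this case does not occur. We use standard properties of the JSJ
decomposition, for which we refer to~\cite[Chapter~1]{AFW}. The manifold~$X$
is irreducible, its boundary is incompressible, and its JSJ pieces are
hyperbolic or Seifert fibred.

The only Seifert manifolds with nonempty boundary whose base orbifold has
nonnegative Euler characteristic are the three manifolds from Case~1. If one
of them were a piece containing a torus of~$\partial X$, it would be all
of~$X$. This is impossible, since~$\pi_1(X)$ contains a nonabelian free group.
Thus every Seifert piece that meets~$\partial X$ has a base orbifold of
negative Euler characteristic.

Let~$P$ be such a piece, and let~$h$ be a regular fibre on a
torus~$T\subset P\cap\partial X$. We claim that~$\omega(h)\ne0$. Otherwise,
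the subspace of~$H^1(X;\R)$ of classes vanishing on~$h$ meets the open
cone~$\mathcal U$. This subspace is rational, so it contains a primitive
integral class~$\eta\in\mathcal U$. The kernel of~$\eta\colon\pi_1(X)\to\Z$ is
the fundamental group of a surface with boundary, so it is free, and~$h$ is a
nontrivial element of it. The centraliser of~$h$ in~$\pi_1(X)$ therefore meets
this kernel in a cyclic group, and hence is solvable. On the other hand, the
centraliser contains a subgroup of index at most two in~$\pi_1(P)$, and hence
a nonabelian free group. This contradiction proves the claim.

The unit vectors~$r_i(T)/|r_i(T)|$ accumulate only in the kernel of~$\omega$,
which does not contain~$h$. Since~$|r_i(T)|\to\infty$, it follows that
$$|\langle r_i(T),h\rangle|\to\infty.$$
For large~$i$, the Seifert fibration of~$P$ thus extends over the fillings,
and the cores are exceptional fibres whose multiplicities tend to infinity.
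The Euler characteristic of the new base orbifold converges to that of the old
one, so it is eventually negative. The filled piece then has a unique Seifert
fibration~\cite{Sc}.

Next, consider a hyperbolic piece which meets~$\partial X$. By Thurston's
hyperbolic Dehn surgery theorem~\cite{Th2}, the filled piece is hyperbolic for
large~$i$, and the cores are closed geodesics whose lengths tend to zero.

For large~$i$, all filled pieces are therefore irreducible and have
incompressible or empty boundary. So~$M_i$ is irreducible and the JSJ tori
of~$X$ are incompressible in~$M_i$. No piece has changed its type, and the
slopes of the Seifert fibres on these tori have not changed either. The tori
thus form the JSJ decomposition of~$M_i$.

Since~$\partial X\ne\emptyset$, at least one piece has been filled. Hence the
JSJ pieces of one fixed manifold contain arbitrarily short closed geodesics,
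or exceptional fibres of arbitrarily large multiplicity. This contradicts the
uniqueness of the JSJ decomposition, of the hyperbolic metrics, and of the
Seifert fibrations.
\end{proof}

\section{Dilatation theory of braids}
\label{braid_section}
Let~$V\subset\Ss^3$ be the exterior of an unknot, which serves as the braid
axis. We regard the closure of a braid as a link in the solid torus~$V$, and
we write~$\Delta^2$ for the full twist. In this section, we bound~$E(\omega)$
from below for the two manifolds in the conclusion of
Proposition~\ref{filling}. We then construct fibred knots from braids.

\begin{prop}
\label{gap}
Let~$(X,J,\omega)$ be a braided triple, where~$X$ is a solid torus
or~$T^2\times[0,1]$. Then one of the following holds.
\begin{enumerate}
\item We have~$E(\omega)\ge4\log\nu$.
\item We have~$E(\omega)=4\log\varphi$, and some homeomorphism~$X\to V$
maps~$J$ to the closure of~$\sigma_1\sigma_2^{-1}$.
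\end{enumerate}
\end{prop}

\subsection{A proof of Proposition~\ref{gap}}
Let~$b_n$ be the minimal dilatation of a pseudo-Anosov braid on~$n\ge3$
strands. We need three known results.

\begin{thm}
\label{known}
The numbers~$b_n$ have the following properties.
\begin{enumerate}
\item \emph{(Tsang--Zeng~\cite{TZ})} $\lim_{n\to\infty}b_n^n=(2+\sqrt3)^2$.
\item \emph{(Song--Ko--Los~\cite{SKL})} $b_4\approx2.2966$ is the largest real
root of $x^4-2x^3-2x+1$.
\item \emph{(Ham--Song~\cite{HS})} $b_5=\nu$, and this value is attained
by~$\sigma_1\sigma_2\sigma_3\sigma_4\sigma_1\sigma_2$.
\end{enumerate}
\end{thm}

The first statement is asymptotic, but it yields a bound for each individual
braid. We derive this in the next two lemmas.

\begin{lem}
\label{annulus}
Every braided triple~$(T^2\times[0,1],J,\omega)$
satisfies $E(\omega)\ge2\log(2+\sqrt3)$.
\end{lem}

\begin{proof}
The cone~$\mathcal U$ is two-dimensional. Choose pairwise distinct primitive
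integral classes~$\eta_j\in\mathcal U$ whose rays converge to the ray
of~$\omega$. Then~$n_j=\|\eta_j\|$ tends to infinity. The fibre of~$\eta_j$
in~$T^2\times[0,1]$ is an annulus, and it meets~$J$ in~$n_j$ points. Its two
boundary circles lie on different tori, so the monodromy preserves each of
them. Regarding one of them as a puncture, we obtain a pseudo-Anosov braid
on~$n_j+1$ strands. By Theorem~\ref{known}(1),
$$E(\omega)=\lim_{j\to\infty}n_j\log\lambda(\eta_j)
\ge\lim_{j\to\infty}n_j\log b_{n_j+1}=2\log(2+\sqrt3).$$
This is the desired bound.
\end{proof}

\begin{lem}
\label{disc}
Every pseudo-Anosov braid~$\beta$ on~$n$ strands
satisfies $\lambda(\beta)^n\ge(2+\sqrt3)^2$.
\end{lem}

\begin{proof}
Represent~$\beta$ by a pseudo-Anosov homeomorphism~$f$ of the sphere
with~$n+1$ marked points. One of them, called~$\infty$, stands for the
boundary of the disc and is fixed. A fixed point of~$f$ with~$k\ge1$ prongs
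has index~$1$ or~$1-k$. Since the Lefschetz number of~$f$ is~$2$, there is a
fixed point~$x\ne\infty$.

Blowing up~$x$ and~$\infty$ gives a homeomorphism of an annulus which
preserves the orientation and both boundary circles. Its mapping torus
is~$T^2\times[0,1]$. The annulus contains~$n'$ marked points, where~$n'=n-1$
if~$x$ is marked and~$n'=n$ otherwise. Let~$J$ be the suspension of these
points and let~$\omega$ be the class of the fibration. This defines a braided
triple with~$E(\omega)=n'\log\lambda(\beta)$. Now apply Lemma~\ref{annulus}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{gap}]
We have~$\nu^4<8.8$ and~$(2+\sqrt3)^2>13.9$. If $X=T^2\times[0,1]$, then
Lemma~\ref{annulus} gives~(1).

Let~$X$ be a solid torus. Then~$\omega$ is a multiple of the class of a
fibration by discs which is transverse to~$J$. So we may identify~$X$ with~$V$
and~$J$ with the closure of a pseudo-Anosov braid~$\beta$ on~$n\ge3$ strands.
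We have
$$e^{E(\omega)}=\lambda(\beta)^{n-1}.$$
For~$n\ge6$, Lemma~\ref{disc} shows that this number is at
least~$(2+\sqrt3)^{5/3}>8.9$. For~$n=5$, it is at least~$\nu^4$, and
for~$n=4$, it is at least~$b_4^3>12$, by Theorem~\ref{known}. In all these
cases,~(1) holds.

Finally, let~$n=3$. The quotient of the three-strand braid group by its
centre~$\langle\Delta^2\rangle$ is~$\mathrm{PSL}(2,\Z)$, where~$\sigma_1$
and~$\sigma_2^{-1}$ map to
$$R=\begin{pmatrix}1&1\\0&1\end{pmatrix}\qquad\text{and}\qquad
L=\begin{pmatrix}1&0\\1&1\end{pmatrix}.$$
The image of~$\beta$ is conjugate to a positive word in~$R$ and~$L$ which
contains both letters. The trace of this word
is~$\lambda(\beta)+\lambda(\beta)^{-1}$. If the word has length at least
three, then the trace is at least~$4$. Hence~$\lambda(\beta)\ge2+\sqrt3$,
and~(1) holds. Otherwise,~$\beta$ is conjugate
to~$\sigma_1\sigma_2^{-1}\Delta^{2j}$ for some~$j$,
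and~$\lambda(\beta)=\varphi^2$. Twisting~$V$ along a meridian disc removes the
factor~$\Delta^{2j}$, which gives~(2).
\end{proof}

\subsection{Twisting along the axis}
Let~$\beta$ be a pseudo-Anosov braid on~$n$ strands whose closure~$J\subset V$
is a knot, and let~$Y$ be the exterior of~$J$ in~$V$. Let~$\mu$ be the
meridian of~$J$. Let~$a,\ell\subset\partial V$ be the meridian and the
longitude of the axis, so that~$\ell$ bounds a disc in~$V$. With the usual
orientations,~$\mu$ and~$a$ form a basis of~$H_1(Y;\Z)$, and~$\ell=n\mu$ in
this group.

For coprime integers~$p\ge1$ and~$q$, let~$V_{p,q}$ be the filling of~$V$
along~$pa-q\ell$, and let~$J_{p,q}$ be the image of~$J$ in it. The
homeomorphism type of~$V_{p,q}$ depends only on~$p$ and on~$q$ modulo~$p$, and
every lens space occurs. We have~$V_{p,q}=\Ss^3$ exactly if~$p=1$. In this
case,~$J_{1,q}$ is the closure of~$\beta\Delta^{2q}$.

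The next result is an instance of McMullen's method of producing small
dilatations from a fibred cone~\cite{Mc}.

\begin{prop}
\label{twist}
Let~$p$ be a positive divisor of~$n$. For all large~$q$ coprime to~$p$, the
knot~$J_{p,q}$ is hyperbolic and fibred. As~$q\to\infty$, the genus~$g_q$ of
its fibre tends to infinity, and
$$\lambda(J_{p,q})^{2g_q}\to\lambda(\beta)^{n-1}.$$
\end{prop}

\begin{proof}
Let~$d\in H^1(Y;\Z)$ be the class of the fibration by punctured discs. It
satisfies~$d(\mu)=0$ and~$d(a)=1$. Define a primitive integral class~$\eta_q$
by
\begin{equation}
\label{class}
\eta_q(\mu)=1,\qquad\eta_q(a)=\frac{qn}{p}.
\end{equation}
The ray of~$\eta_q$ converges to the ray of~$d$. For large~$q$, the
class~$\eta_q$ thus lies in the fibred cone of~$d$, and
$$E(\eta_q)\to E(d)=(n-1)\log\lambda(\beta).$$
Since~$\eta_q(pa-q\ell)=0$, the fibration extends over the filling.
Since~$\eta_q(\mu)=1$, it makes~$J_{p,q}$ a fibred knot. By~\eqref{boundary}
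with~$v=\ell$, exactly~$n/p$ boundary components of the fibre are capped off.
Hence
$$2g_q-1=\|\eta_q\|-\frac np\to\infty.$$

Consider the suspension flow of~$\beta$. The prongs of the unstable foliation
at the boundary of the disc give a closed orbit~$\gamma$ on~$\partial V$,
with~$d(\gamma)>0$. By Theorem~\ref{fried}(3), this orbit
contributes~$\eta_q(\gamma)$ prongs to the~$n/p$ capped punctures of the
monodromy of~$\eta_q$. These punctures are permuted cyclically,
and~$\eta_q(\gamma)\to\infty$. For large~$q$, each of them therefore has at
least two prongs. So~$J_{p,q}$ is hyperbolic
and~$\lambda(J_{p,q})=\lambda(\eta_q)$. We conclude that
$$2g_q\log\lambda(J_{p,q})=\frac{2g_q}{\|\eta_q\|}E(\eta_q)$$
converges to~$(n-1)\log\lambda(\beta)$.
\end{proof}

\section{Limits of fibred links of small dilatation}
\label{limit_section}
The following theorem reduces our problem to the situation of
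Section~\ref{braid_section}.

\begin{thm}
\label{structure}
Let~$L_i$ be hyperbolic fibred links in a closed three-manifold~$M$. Assume
that~$|\chi(L_i)|\to\infty$ and that~$|\chi(L_i)|\log\lambda(L_i)$ is bounded.
After passing to a subsequence, there is a braided triple~$(X,J,\omega)$
with~$J\neq\emptyset$ such that the following hold.
\begin{enumerate}
\item For each~$i$, the manifold~$M$ is a Dehn filling of~$X$, and~$L_i$ is
the union of~$J$ and some of the cores. On each boundary torus of~$X$, the
filling slopes for different~$i$ are distinct.
\item $|\chi(L_i)|\log\lambda(L_i)\to E(\omega)$.
\item $X$ is~$M$, a solid torus, or~$T^2\times[0,1]$.
\end{enumerate}
\end{thm}

\begin{proof}
Write~$\chi_i=\chi(L_i)$ and~$\lambda_i=\lambda(L_i)$.

\emph{Step 1: a common exterior.}
Remove from~$M$ a neighbourhood of~$L_i$ and of all singular orbits of the
suspension flow of its monodromy. By Theorem~\ref{flm}, we may pass to a
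subsequence and identify all the resulting manifolds with one manifold~$N$.
On each boundary torus~$T$ of~$N$, let~$r_i(T)$ be the meridian of the curve
that was removed. Filling along these slopes gives back~$M$.

We pass to a further subsequence such that each torus~$T$ has the following
two properties. First, it comes either from~$L_i$ for all~$i$, or from a
singular orbit for all~$i$. We call it a \emph{link torus} or an \emph{orbit
torus} accordingly. Second, the slopes~$r_i(T)$ are either all equal or
pairwise distinct. We call~$T$ \emph{constant} or \emph{varying} accordingly.
On a varying torus,~$|r_i(T)|\to\infty$.

Let~$Y$ be obtained from~$N$ by filling the constant orbit tori. For each~$i$,
this manifold is the mapping torus of the monodromy of~$L_i$, punctured at an
invariant set of~$s_i$ singularities. So~$Y$ is hyperbolic.
Let~$\omega_i\in H^1(Y;\Z)$ be the class of this fibration. Then
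$$\|\omega_i\|=|\chi_i|+s_i\qquad\text{and}\qquad
\lambda(\omega_i)=\lambda_i.$$
Moreover,~$\omega_i(r_i(T))$ is~$\pm1$ on link tori and~$0$ on orbit tori.

\emph{Step 2: the limit class.}
The Euler--Poincar\'e formula gives~$s_i\le2|\chi_i|$. Hence~$E(\omega_i)$ is
bounded. By Theorem~\ref{fried}(2), we may assume
that~$\omega_i/\|\omega_i\|$ converges to a class~$\omega$ in a fibred cone
of~$Y$. We have~$|\omega_i(r_i(T))|\le1$ and~$\|\omega_i\|\to\infty$. It
follows that
\begin{equation}
\label{direction}
\frac{\omega(r_i(T))}{|r_i(T)|}\to0
\end{equation}
for every boundary torus~$T$ of~$Y$. In particular,~$\omega$ vanishes on the
slope of every constant link torus.

Let~$X$ be obtained from~$Y$ by filling the constant link tori, and let~$J$ be
the union of their cores. Then~$(X,J,\omega)$ is a braided triple. The
boundary of~$X$ consists exactly of the varying tori. This proves~(1).

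\emph{Step 3: the remaining singularities are negligible.}
Let~$T$ be an orbit torus in~$\partial Y$, which is necessarily varying.
Suppose that the fibre of~$\omega_i$ has~$k_i(T)$ boundary components on~$T$.
The restriction map~$H^1(Y;\R)\to H^1(T;\R)$ is linear, so~\eqref{boundary}
gives
$$k_i(T)\,|r_i(T)|\le C\,\|\omega_i\|$$
for a constant~$C$ which does not depend on~$i$.
Thus~$k_i(T)/\|\omega_i\|\to0$. Summing over the orbit tori in~$\partial Y$,
we obtain~$s_i/\|\omega_i\|\to0$. By the continuity of~$E$,
$$|\chi_i|\log\lambda_i
=\Bigl(1-\frac{s_i}{\|\omega_i\|}\Bigr)E(\omega_i)\to E(\omega).$$
This proves~(2).

\emph{Step 4: the topology of~$X$.}
If~$X$ is closed, then~$X=M$. Otherwise, the hypotheses of
Proposition~\ref{filling} hold by~\eqref{direction}, so~$X$ is a solid torus
or~$T^2\times[0,1]$. This proves~(3). Since~$Y$ is hyperbolic and has nonempty
boundary, we have~$X\ne Y$ in each case. Hence~$J\ne\emptyset$.
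\end{proof}

\subsection{Proofs of Theorems~\ref{lens} and~\ref{links}}

\begin{proof}[Proof of Theorem~\ref{lens}]
Let~$M$ be~$\Ss^3$ or a lens space, so that~$M\cong V_{p,q}$ for some~$p$ and
for all~$q$ in one residue class modulo~$p$. Consider the
braid~$\sigma_1\sigma_2^{-1}\sigma_3\sigma_4^{-1}\cdots$ on~$3p$ strands in
which every generator occurs once. Its closure is a knot. It is pseudo-Anosov,
because its lift to the double branched cover of the disc arises from Penner's
construction~\cite{Pe1}. Proposition~\ref{twist} now shows
that~$\liminf\delta_g(M)^g$ is finite.

Conversely, assume that this lower limit is finite. Then
Theorem~\ref{structure} applies to a sequence of knots in~$M$. Since~$J$ is
nonempty, each of these knots is the image of~$J$. A fibred knot is
null-homologous, while~$J$ has infinite order in~$H_1(X;\Z)$. Hence~$X$ is not
closed, and~$M$ is a filling of a solid torus or of~$T^2\times[0,1]$. So~$M$
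is~$\Ss^3$, a lens space, or~$\Ss^1\times\Ss^2$.

It remains to exclude~$\Ss^1\times\Ss^2$. Only one slope on a solid torus
gives this manifold, so we would have~$X=T^2\times[0,1]$. For each~$i$, the
two filling slopes would agree in~$H_1(X;\Z)\cong\Z^2$, and the class of~$J$
would be a multiple of this slope. But the class of~$J$ is nonzero and the
slopes are pairwise distinct, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{links}]
We may assume that the lower limit is finite, and pass to a subsequence which
converges to it. Apply Theorem~\ref{structure}. The manifold~$X$ fibres over
the circle and~$M$ does not, so~$X$ is a solid torus or~$T^2\times[0,1]$. By
Proposition~\ref{gap}, we have~$E(\omega)\ge4\log\varphi$.
\end{proof}

\section{Minimal dilatations in the three-sphere}
\label{sphere_section}
We first show that there is a gap between the knots~$K_m$ and all other knots.

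\begin{thm}
\label{others}
Let~$L_i\subset\Ss^3$ be hyperbolic fibred knots whose genera~$g_i$ tend to
infinity. Assume that no~$L_i$ is one of the knots~$K_m$ or the mirror image
of one. Then
$$\liminf_{i\to\infty}\lambda(L_i)^{g_i}\ge\nu^2.$$
\end{thm}

\begin{proof}
Suppose not, and pass to a subsequence along which~$\lambda(L_i)^{g_i}$
converges to a number smaller than~$\nu^2$. Since~$|\chi(L_i)|=2g_i-1$,
Theorem~\ref{structure} provides a braided triple~$(X,J,\omega)$
with~$E(\omega)<4\log\nu$. We have~$X\ne\Ss^3$, because~$X$ fibres over the
circle. By Proposition~\ref{gap}, we may identify~$X$ with~$V$ and~$J$ with
the closure of~$\sigma_1\sigma_2^{-1}$.

Each pair~$(\Ss^3,L_i)$ is therefore homeomorphic to~$(V_{1,q},J_{1,q})$ for
some integer~$q$. Up to mirror image,~$L_i$ is thus the closure
of~$\sigma_1\sigma_2^{-1}\Delta^{2q}$. For~$q>0$, this is~$K_q$. For~$q=0$, it
is the unknot, which is not hyperbolic. For~$q<0$, its mirror image is the
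closure of~$\sigma_1^{-1}\sigma_2\Delta^{-2q}$. This is~$K_{-q}$,
since~$\sigma_1^{-1}\sigma_2$ is conjugate to~$\sigma_1\sigma_2^{-1}$. Every
case contradicts the hypothesis.
\end{proof}

For the upper bounds, we apply Proposition~\ref{twist} with~$p=1$. Let~$\beta$
have~$n$ strands and exponent sum~$e$. For large~$q$, the
braid~$\beta\Delta^{2q}$ is positive, so Seifert's algorithm produces the
fibre of its closure~\cite{St}. The genus is therefore given by
$$2g_q=e+qn(n-1)-n+1.$$
Table~\ref{braids} lists the four braids that we use. Each of them permutes
its strands cyclically. The first three correspond to the matrices~$RL$,
$R^3L$ and~$RL^3$, whose traces are~$3$,~$5$ and~$5$. The last one is the
braid from Theorem~\ref{known}(3).

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|c|}
\hline
$\beta$ & $n$ & $\lambda(\beta)$ & $g_q$ &
$\lim\lambda(J_{1,q})^{g_q}$\\ \hline
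$\sigma_1\sigma_2^{-1}$ & 3 & $\varphi^2$ & $3q-1$ & $\varphi^2$\\ \hline
$\sigma_1^3\sigma_2^{-1}$ & 3 & $\frac{5+\sqrt{21}}2$ & $3q$ &
$\frac{5+\sqrt{21}}2$\\ \hline
$\sigma_1\sigma_2^{-3}$ & 3 & $\frac{5+\sqrt{21}}2$ & $3q-2$ &
$\frac{5+\sqrt{21}}2$\\ \hline
$\sigma_1\sigma_2\sigma_3\sigma_4\sigma_1\sigma_2$ & 5 & $\nu$ & $10q+1$ &
$\nu^2$\\ \hline
\end{tabular}
\smallskip
\caption{Four twist families of fibred knots.}
\label{braids}
\end{table}

\begin{proof}[Proof of Theorem~\ref{exact}]
By the first row of Table~\ref{braids}, the knot~$K_m$ is hyperbolic and
fibred of genus~$g=3m-1$ for large~$m$, and~$\lambda(K_m)^g\to\varphi^2$.
Suppose that for infinitely many~$m$, some hyperbolic fibred knot of
genus~$3m-1$, other than~$K_m$ and its mirror image, has dilatation at
most~$\lambda(K_m)$. Since~$\varphi^2<\nu^2$, these knots contradict
Theorem~\ref{others}. For large~$m$, the minimum is hence attained exactly
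by~$K_m$ and its mirror image.

It remains to compute~$\lambda(K_m)$. For~$\beta=\sigma_1\sigma_2^{-1}$,
McMullen found the Teichm\"uller polynomial of the fibred cone of~$d$,
see~\cite[Section~11]{Mc} and~\cite{Hi}. His result says that a primitive
class~$\eta$ in this cone with~$\eta(\mu)=s$ and~$\eta(a)=u$ has as its
dilatation the largest real root of
$$x^{2u}-x^{u+s}-x^u-x^{u-s}+1.$$
By the proof of Proposition~\ref{twist}, we
have~$\lambda(K_m)=\lambda(\eta_m)$ for large~$m$. By~\eqref{class}, the
class~$\eta_m$ has~$s=1$ and~$u=3m=g+1$. This gives the stated polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{limits}]
Part~(a) follows from Theorem~\ref{exact} and the first row of
Table~\ref{braids}.

For~(b), fix a residue class other than~$2$ modulo~$3$. It contains none of
the genera of the knots~$K_m$. By Theorem~\ref{others}, the lower limit along
this class is at least~$\nu^2$. The class contains infinitely many numbers of
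the form~$10q+1$, so the last row of Table~\ref{braids} shows that the lower
limit equals~$\nu^2$. Every large number in the class is of the form~$3q$
or~$3q-2$, so the second and third rows give the bound on the upper limit.
Finally, the sequence does not converge, since~$\varphi^2<\nu^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFW} M.~Aschenbrenner, S.~Friedl and H.~Wilton,
\emph{3-manifold groups}, European Mathematical Society, 2015.

\bibitem{BM} K.~L.~Baker and K.~Motegi,
\emph{Seifert vs.\ slice genera of knots in twist families and a braid axis
conjecture}, Proc. Lond. Math. Soc. \textbf{119} (2019).

\bibitem{FLM} B.~Farb, C.~J.~Leininger and D.~Margalit,
\emph{Small dilatation pseudo-Anosov homeomorphisms and 3-manifolds},
Adv. Math. \textbf{228} (2011).

\bibitem{Fr1} D.~Fried,
\emph{Fibrations over $S^1$ with pseudo-Anosov monodromy}, in: Travaux de
Thurston sur les surfaces, Ast\'erisque \textbf{66--67} (1979).

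\bibitem{Fr2} D.~Fried,
\emph{Flow equivalence, hyperbolic systems and a new zeta function for flows},
Comment. Math. Helv. \textbf{57} (1982).

\bibitem{HS} J.-Y.~Ham and W.~T.~Song,
\emph{The minimum dilatation of pseudo-Anosov 5-braids},
Experiment. Math. \textbf{16} (2007).

\bibitem{Hi} E.~Hironaka,
\emph{Small dilatation mapping classes coming from the simplest hyperbolic
braid}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{Hi2} E.~Hironaka,
\emph{Penner sequences and asymptotics of minimum dilatations for subfamilies
of the mapping class group}, Topology Proc. \textbf{44} (2014).

\bibitem{HT} E.~Hironaka and C.~C.~Tsang,
\emph{Standardly embedded train tracks and pseudo-Anosov maps with minimum
expansion factor}, arXiv:2210.13418.

\bibitem{HK} S.~Hirose and E.~Kin,
\emph{Braids, entropies and fibered 2-fold branched covers of 3-manifolds},
arXiv preprint, 2020.

\bibitem{Mc} C.~T.~McMullen,
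\emph{Polynomial invariants for fibered 3-manifolds and Teichm\"uller
geodesics for foliations}, Ann. Sci. \'Ecole Norm. Sup. \textbf{33} (2000).

\bibitem{Pe1} R.~C.~Penner,
\emph{A construction of pseudo-Anosov homeomorphisms},
Trans. Amer. Math. Soc. \textbf{310} (1988).

\bibitem{Pe2} R.~C.~Penner,
\emph{Bounds on least dilatations},
Proc. Amer. Math. Soc. \textbf{113} (1991).

\bibitem{Sc} P.~Scott,
\emph{The geometries of 3-manifolds},
Bull. London Math. Soc. \textbf{15} (1983).

\bibitem{SKL} W.~T.~Song, K.~H.~Ko and J.~E.~Los,
\emph{Entropies of braids},
J. Knot Theory Ramifications \textbf{11} (2002).

\bibitem{St} J.~R.~Stallings,
\emph{Constructions of fibred knots and links},
Proc. Sympos. Pure Math. \textbf{32} (1978).

\bibitem{Th1} W.~P.~Thurston,
\emph{A norm for the homology of 3-manifolds},
Mem. Amer. Math. Soc. \textbf{59} (1986).

\bibitem{Th2} W.~P.~Thurston,
\emph{The geometry and topology of three-manifolds},
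lecture notes, Princeton University, 1979.

\bibitem{Th3} W.~P.~Thurston,
\emph{Hyperbolic structures on 3-manifolds, II: Surface groups and 3-manifolds
which fiber over the circle}, arXiv:math/9801045.

\bibitem{TZ} C.~C.~Tsang and X.~Zeng,
\emph{Minimum dilatations of pseudo-Anosov braids}, arXiv:2412.01648.

\end{thebibliography}
\end{document}
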